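\documentclass[11pt]{article}

\usepackage[margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\allowdisplaybreaks
\setlist{itemsep=2pt,topsep=4pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\body}{\mathcal{B}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title{Secret keys from single-copy measurements\\
up to the entanglement limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider two parties who measure each copy of a shared quantum state $\rho$
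separately and then process the outcomes classically, while an eavesdropper
with a quantum memory holds the purification. We prove that they can agree
on a secret key at a positive rate whenever $\rho$ lies outside the body
$\body$ of states satisfying
\[
 |\bra{x_0y_0}\rho\ket{x_1y_1}|^2\le
 \bra{x_0y_1}\rho\ket{x_0y_1}\,\bra{x_1y_0}\rho\ket{x_1y_0}
\]
for all local vectors $x_0,x_1,y_0,y_1$. For two qubits $\body$ is the set of
separable states. Hence every qubit channel that does not break entanglement
supports prepare-and-measure key distribution, which answers a question of
Ac\'in et al.\ and of Bae and Ac\'in.

Standard measurements suffice, provided that the bases are not announced.
The six-state signals then have error threshold exactly $1/3$, and the BB84
signals tolerate every error rate below $3/14$. With public bases the
thresholds were recently shown to be $0.2763\ldots$ and $1/5$. Complete sets
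of mutually unbiased bases in dimension $d$ have threshold $(d-1)/(d+1)$.
Coherent states with heterodyne detection give a key over every
phase-insensitive Gaussian channel that does not break entanglement.
\end{abstract}

\section{Introduction}\label{sec:introduction}

How noisy may a quantum channel be if it is still to carry a secret key? A
channel that breaks entanglement is useless, since Eve can simulate it by
intercepting and resending the signals~\cite{curty}. Over every other qubit
channel Alice and Bob can distill entanglement, and with it a key, but only by
storing quantum systems and operating on them jointly. In a
\emph{prepare-and-measure} protocol they have no such means: Alice sends
signals one at a time, Bob measures each on arrival, and the rest is classical
computation and public discussion. Ac\'in et al.~\cite{acin2006} and Bae and
Ac\'in~\cite{bae} asked whether this restriction lowers the tolerable noise.
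Their analysis of qubit channels suggested that it does, so that some weakly
entangling channels would be useless for all such protocols.

The question is conveniently stated for states. A \emph{source} consists of a
bipartite state $\rho$ and one measurement for each party. Alice and Bob apply
these measurements to independent copies of $\rho$, and Eve keeps the
purification of every copy. The source \emph{yields a key} if local randomness
and authenticated public discussion turn the outcomes into common secret bits
at a positive asymptotic rate, with vanishing error in trace norm. A random
choice of basis is a part of the outcome, and it stays private unless its
owner announces it. When $\rho$ is obtained by sending half of an entangled
pure state through a channel, Alice's measurement amounts to preparing a
signal, and we recover the prepare-and-measure setting under collective
attacks.

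This paper shows that for qubits the restriction does not lower the tolerable
noise. Define a body $\body$ of bipartite states by
\begin{equation}\label{eq:body}
 \rho\in\body\quad\Longleftrightarrow\quad
 |\bra{x_0y_0}\rho\ket{x_1y_1}|^2\le
 \bra{x_0y_1}\rho\ket{x_0y_1}\,\bra{x_1y_0}\rho\ket{x_1y_0}
\end{equation}
for all vectors $x_0,x_1$ of Alice and $y_0,y_1$ of Bob. These are the states
usually called $1$-undistillable.

\begin{theorem}[key outside the body]\label{thm:body}
If $\rho\notin\body$, then $\rho$ yields a key with suitable single-copy
measurements having at most six outcomes each.
\end{theorem}

In the smallest dimensions this is a complete answer.

\begin{corollary}[qubit states and channels]\label{cor:qubit}
A state on $\C^2\otimes\C^2$ or $\C^2\otimes\C^3$ yields a key with some
single-copy measurements if and only if it is entangled. A qubit channel
supports prepare-and-measure key distribution if and only if it does not break
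entanglement.
\end{corollary}

\begin{proof}
Separable states yield no key~\cite{curty}. If $\rho$ is entangled, then in
these dimensions its partial transpose satisfies $\bra v\rho^{T_B}\ket v<0$
for some vector $v$~\cite{horodecki}. The Schmidt rank of $v$ is at most two,
so $v=x_0\otimes\bar y_1+x_1\otimes\bar y_0$, and
\[
 \bra v\rho^{T_B}\ket v=
 \bra{x_0y_1}\rho\ket{x_0y_1}+\bra{x_1y_0}\rho\ket{x_1y_0}
 +2\re\bra{x_0y_0}\rho\ket{x_1y_1}.
\]
By the inequality of arithmetic and geometric means, \eqref{eq:body} fails,
and Theorem~\ref{thm:body} applies. For a channel, use its Choi state.
\end{proof}

The measurements need not be tailored to the state. Suppose that $\C^d$ has
$d+1$ mutually unbiased bases, as it does for every prime
power~$d$~\cite{wootters}. Alice measures in a uniformly random one of them,
and Bob independently measures in the complex conjugate of a uniformly random
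one. The \emph{error rate} $Q$ is the probability of different outcomes given
equal choices. For $d=2$ these are the six-state measurements, and keeping
only the $X$ and $Z$ bases gives the BB84 measurements. In the
continuous-variable protocol of~\cite{weedbrook}, Alice sends a coherent state
$\ket\alpha$ with $\alpha$ a centered circular Gaussian of any fixed positive
variance, and Bob heterodynes. The phase-insensitive Gaussian channel with
gain $\eta>0$ and noise $m\ge\max(0,\eta-1)$ maps $\ket\alpha$ to the thermal
state of mean photon number $m$ displaced by $\sqrt\eta\,\alpha$.

\begin{theorem}[exact thresholds]\label{thm:thresholds}
\leavevmode
\begin{enumerate}
\item With $d+1$ mutually unbiased bases, every state with error rate
$Q<(d-1)/(d+1)$ yields a key. For each $Q$ with $(d-1)/(d+1)\le Q\le(d-1)/d$,
some state with error rate $Q$ does not. In particular, the six-state
threshold is $1/3$.
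\item Coherent states and heterodyne detection yield a key over the Gaussian
channel with parameters $\eta,m$ if and only if $m<\eta$.
\end{enumerate}
\end{theorem}

In both cases the outcome statistics determine the state, so it is legitimate
for the protocol to depend on it. The BB84 statistics do not determine the
state, and one protocol has to defeat all compatible attacks.

\begin{theorem}[BB84]\label{thm:bb84}
For every $Q<3/14=0.2142\ldots$ there is a classical protocol that extracts a
key from the BB84 measurements of every two-qubit state with error rate $Q$,
at a positive rate depending only on $Q$.
\end{theorem}

Corollary~\ref{cor:qubit} was known against an eavesdropper who must measure
each of her systems before the public
discussion~\cite{gisinwolf,acin2003}. Against a quantum memory, Gottesman and
Lo~\cite{gottesmanlo} and then Chau~\cite{chau} used two-way communication,
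the latter reaching $Q=1/5$ for BB84 and $Q=(5-\sqrt5)/10$ for six states.
Intercept-resend attacks give the upper bounds $1/4$ and $1/3$. Bae and
Ac\'in~\cite{bae} found Chau's values again for Maurer's repetition
protocol~\cite{maurer}, together with their analogues in dimension $d$, and
Khatri and L\"utkenhaus~\cite{khatri} conjectured that the six-state value
cannot be improved. Three recent papers~\cite{sun,resolution,tight} prove that
Chau's values are optimal among all classical protocols. Those converses
concern the customary model, in which the basis of every retained signal is
public. Theorems~\ref{thm:thresholds} and~\ref{thm:bb84} show that this
convention costs noise tolerance, and that for six states it accounts for the
whole gap.

The closest positive result is in~\cite{tight}, where a key is obtained from
every entangled two-qubit state using quantum operations on two qubits per
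party. Corollary~\ref{cor:qubit} removes these joint operations. Similarly,
Mele, Lami, and Giovannetti~\cite{mele} reached the limit $m<\eta$ for
Gaussian channels by entanglement distillation, whereas the protocol with
Gaussian measurements analyzed in~\cite{navascues} stops short of the
entanglement limit under collective attacks. In high dimension some
hypothesis beyond entanglement is needed, as the example of~\cite{openai}
shows.

One step of our proof resembles the treatment of multiplication in the work of
Yashunsky and Tabalin on read-once polynomials~\cite{yt}. They split a law on
a finite field into its zero atom, a constant floor, and a residual. In a
product of independent elements, every term containing a floor is again a
floor, and the residuals are convolved only with one another. A region defined
by comparing the residual with a multiplicative mass is then stable under
products. We apply a similar decomposition to operator-valued laws. Label the four
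equatorial six-state outcomes by the nonzero elements of $\F_5$, and both poles
by zero. The floor is a multiple of the identity, and the residual of a product
of $n$ labels is the coherence $\ket{0\cdots0}\bra{1\cdots1}$. Both sides
of~\eqref{eq:body} are multiplicative as well. We use this from outside the
body, where it raises any violation to the $n$th power.

The difficulty is that the floor is large. We overcome it by scattering the
product blocks, at a small density $\varepsilon$, among blank blocks in which
every outcome is $\ket0$. The floor has order $\varepsilon$, but it does not
depend on the key bit. To second order in $\varepsilon$, the mixture acts like
a projection onto the entangled vector
$\ket{0\cdots0}\pm\varepsilon\ket{1\cdots1}$. This step needs private bases,
since the bases reveal which blocks are blank.

Several ingredients have precedents. Products of equatorial outcomes detect
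the same coherence in Mermin's inequality~\cite{mermin}; a large multiple of
the identity makes any Hermitian operator separable~\cite{zyczkowski}; the
second-order cost of sparse signaling underlies covert
communication~\cite{bash}; and bases are withheld, for another purpose,
in~\cite{sarg}. We claim only positivity of the rates, which are extremely
small, and we do not determine the exact BB84 threshold
(Remark~\ref{rem:bb84}).

The argument proceeds in three stages.
\begin{enumerate}
\item Section~\ref{sec:body} puts \eqref{eq:body} in operator form and reduces
key agreement to a comparison of two numbers.
\item Sections~\ref{sec:multiplication} and~\ref{sec:dilution} construct the
multiplication and dilution gates. Section~\ref{sec:assembly} combines them
and proves Theorems~\ref{thm:body} and~\ref{thm:thresholds}.
\item Section~\ref{sec:bb84} treats BB84, where only the dilution gate is
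available, by passing to a Gaussian limit.
\end{enumerate}
Two standard estimates are proved in Appendices~\ref{app:repetition}
and~\ref{app:gaussian}.

\section{The body \texorpdfstring{$\body$}{B}}\label{sec:body}

We first describe what classical processing can do to a source, and what it
must achieve to produce a key.

\subsection{Notation}\label{subsec:notation}

Fix a source, and let $\psi$ be a purification of $\rho$. Let $M$ be the
measurement of one party. An operator on $n$ copies of that party's system is
\emph{accessible} if it equals $\int\varphi\,\mathrm dM^{\otimes n}$ for a
bounded complex function $\varphi$ of the $n$ outcomes. It is a \emph{filter}
if the weight $\varphi$ can be chosen nonnegative. The identity is a filter,
and filters are closed under tensor products and nonnegative linear
combinations. For filters $A$ of Alice and $B$ of Bob on $n$ copies, put
\begin{equation}\label{eq:sigma}
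 \sigma(A,B):=\tr_{\mathrm{Alice},\mathrm{Bob}}
 \bigl[(A\otimes B\otimes I)\proj\psi^{\otimes n}\bigr].
\end{equation}
Suppose the weights are scaled to be at most one, and each party accepts its
block of outcomes with probability equal to the weight. Then $\sigma(A,B)$ is
Eve's unnormalized state on the event that both accept. Applying a filter is
thus a purely classical operation.

Table~\ref{tab:notation} lists the symbols used in more than one section.

\begin{table}[ht]
\centering\small
\begin{tabular}{@{}lll@{}}
\toprule
Symbol & Meaning & Introduced\\
\midrule
$\rho$, $\psi$ & shared state and its purification & \S\ref{subsec:notation}\\
$\sigma(A,B)$ & Eve's state after two filters & \eqref{eq:sigma}\\
$V_i$, $W_j$;\ $e_{ij}$ & a frame; its four vectors & \eqref{eq:vectors}\\
$q$ & level of a frame & \eqref{eq:level}\\
$s,t$ & the bits of Alice and Bob, in $\{+1,-1\}$ & \S\ref{subsec:repetition}\\
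$\Omega$;\ $\Xi$ & Eve's overlap; the cross ratio & \eqref{eq:Omega-Xi}\\
$n$;\ $\kappa$ & block length; floor & \S\ref{sec:multiplication}\\
$\varepsilon$;\ $f_{ij}$, $f(\alpha,\beta)$ & dilution; diluted vectors &
Lemma~\ref{lem:floor}\\
\bottomrule
\end{tabular}
\caption{Recurring symbols.}\label{tab:notation}
\end{table}

\subsection{Frames}\label{subsec:frames}

A \emph{frame} consists of two bounded operators $V_0,V_1$ from Alice's space
to a common Hilbert space, and two such operators $W_0,W_1$ for Bob. Its
vectors are
\begin{equation}\label{eq:vectors}
 e_{ij}:=(V_i\otimes W_j\otimes I)\psi,\qquad
 \langle e_{ij},e_{kl}\rangle
 =\tr\bigl[\rho\,(V_i^*V_k\otimes W_j^*W_l)\bigr].
\end{equation}
Frames on several copies are defined in the same way. Call the frame
\emph{admissible} if $V_0^*V_0$ and $W_0^*W_0$ are filters and $V_0^*V_1$ and
$W_0^*W_1$ are accessible. Call it \emph{violating} if
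\begin{equation}\label{eq:violating}
 |\langle e_{00},e_{11}\rangle|>\|e_{10}\|\,\|e_{01}\|.
\end{equation}
For $V_i=\bra{x_i}$ and $W_j=\bra{y_j}$ this is the negation of the inequality
in~\eqref{eq:body}. For general operators it is the entanglement criterion of
W\"olk, Huber, and G\"uhne~\cite{wolk}. Finally, the frame has \emph{level}
$q$ if
\begin{equation}\label{eq:level}
 \|e_{00}\|=1,\qquad \langle e_{00},e_{11}\rangle=1,\qquad
 \|e_{10}\|^2\le q,\qquad \|e_{01}\|^2\le q.
\end{equation}

\begin{lemma}[normalization]\label{lem:normalization}
A source with an admissible violating frame has an admissible frame of some
level $q<1$.
\end{lemma}

\begin{proof}
Multiplying $V_0$ by a positive number, or $V_1$ or $W_1$ by a nonzero complex
number, preserves both admissibility and~\eqref{eq:violating}. Scale $V_0$ and
then $V_1$ to obtain the two equalities in~\eqref{eq:level}. Now
$\|e_{10}\|\,\|e_{01}\|<1$, so there is $c>0$ with $c\|e_{10}\|<1$ and
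$\|e_{01}\|<c$. Replace $(V_1,W_1)$ by $(cV_1,W_1/c)$.
\end{proof}

\subsection{The repetition criterion}\label{subsec:repetition}

Let $A_\pm$ and $B_\pm$ be filters on the same number of copies. A
\emph{cover} of them is a family of four positive operators $\sigma_{st}$ on a
finite-dimensional space such that one quantum channel maps each
$\sigma_{st}$ to $\sigma(A_s,B_t)$. Handing Eve the cover can only help her.
Write $w_{st}=\tr\sigma_{st}$, assume $w_{++}w_{--}>0$, and set
\begin{equation}\label{eq:Omega-Xi}
 \Omega:=\frac{\bigl(\tr\sqrt{\sigma_{++}}\sqrt{\sigma_{--}}\bigr)^2}
              {w_{++}w_{--}},\qquad
 \Xi:=\frac{w_{+-}w_{-+}}{w_{++}w_{--}}.
\end{equation}
The overlap $\Omega\le1$ measures Eve's difficulty in distinguishing the two
agreements. The cross ratio $\Xi$ measures how often the parties disagree.

\begin{lemma}[repetition]\label{lem:repetition}
Suppose four filters have a cover of dimension at most $D$ with
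$\Omega\ge\Omega_0>\Xi_0\ge\Xi$, where $\Xi_0>0$. Then the source yields a
key. The protocol depends only on the weights of the filters and on
$\Omega_0,\Xi_0,D$, and its rate is determined by these data and the outcome
statistics.
\end{lemma}

This is a version of the known Chernoff criterion for advantage
distillation~\cite{maurerwolf,stasiuk}. Appendix~\ref{app:repetition} gives a
proof with the stated uniformity.

\section{Multiplication: floor and residual}\label{sec:multiplication}

Let $\chi$ be the character of $\F_5^\times$ with $\chi(2)=\mathrm i$, so that
$\chi(\pm1)=\pm1$. For an operator $K$ on one copy and a number $\kappa>0$,
consider the operator-valued law
\begin{equation}\label{eq:floor-residual}
 G_g:=\kappa I+\chi(g)K+\overline{\chi(g)}K^*,\qquad g\in\F_5^\times.
\end{equation}
Its floor is $\kappa I$, and the other two terms form its residual. If $K$ is
accessible with weight $\varphi$, then $G_g$ has weight
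$\kappa+2\re(\chi(g)\varphi)$. Every $G_g$ is therefore a filter once
$\kappa\ge2\|\varphi\|_\infty$.

\begin{lemma}[floor and residual of a product]\label{lem:convolution}
For $n\ge1$ and $g\in\F_5^\times$,
\begin{equation}\label{eq:convolution}
 \sum_{g_1\cdots g_n=g}G_{g_1}\otimes\cdots\otimes G_{g_n}
 =4^{n-1}\Bigl(\kappa^nI+\chi(g)K^{\otimes n}
 +\overline{\chi(g)}(K^*)^{\otimes n}\Bigr).
\end{equation}
In particular, if all $G_g$ are filters, then so are
$\kappa^nI\pm\bigl(K^{\otimes n}+(K^*)^{\otimes n}\bigr)$.
\end{lemma}

\begin{proof}
The characters $1,\chi,\bar\chi$ are distinct. The convolution of two distinct
characters of $\F_5^\times$ vanishes, and the convolution of a character with
itself is four times that character. Induction on $n$ gives
\eqref{eq:convolution}. For the last assertion take $g=\pm1$.
\end{proof}

\begin{theorem}[multiplication gate]\label{thm:multiplication}
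Let $(V_i,W_j)$ be an admissible frame of level $q$, and let $n\ge1$. Then
$\tilde V_i=V_i^{\otimes n}$, $\tilde W_j=W_j^{\otimes n}$ is a frame of level
$q^n$. Moreover, there are positive operators $F_A(\varepsilon)$, uniformly
bounded for $0<\varepsilon\le1$, such that
\begin{equation}\label{eq:gate}
 (\tilde V_0+s\varepsilon\tilde V_1)^*(\tilde V_0+s\varepsilon\tilde V_1)
 +\varepsilon F_A(\varepsilon)
\end{equation}
is a filter for both $s=\pm1$. The same holds on Bob's side.
\end{theorem}

\begin{proof}
The new vectors are $e_{ij}^{\otimes n}$, so every inner product is raised to
the $n$th power. Put $K=V_0^*V_1$ and choose $\kappa\ge\|V_1\|^2$ so large that
all $G_g$ are filters. Then
\[
 F_A(\varepsilon):=\kappa^nI-\varepsilon\tilde V_1^*\tilde V_1
\]
lies between $0$ and $\kappa^nI$. Since $s^2=1$, the operator \eqref{eq:gate}
equals
\begin{equation}\label{eq:blank-marked}
 (V_0^*V_0)^{\otimes n}
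 +\varepsilon\Bigl[\kappa^nI+s\bigl(K^{\otimes n}+(K^*)^{\otimes n}\bigr)\Bigr].
\end{equation}
The first term is a filter by admissibility, and the second by
Lemma~\ref{lem:convolution}.
\end{proof}

\section{Dilution: the second-order core}\label{sec:dilution}

We now show that the floor in~\eqref{eq:gate} does not affect the leading
terms of $\log\Omega$ and $\log\Xi$. Throughout this section $(V_i,W_j)$ is a
frame on some number $n$ of copies, and $F_A,F_B$ are positive operators that
may depend on $\varepsilon$ but are uniformly bounded. For real
$\alpha,\beta$ put
\begin{equation}\label{eq:diluted}
\begin{aligned}
 A_\alpha&=(V_0+\alpha\varepsilon V_1)^*(V_0+\alpha\varepsilon V_1)
           +\varepsilon F_A,\\
 B_\beta&=(W_0+\beta\varepsilon W_1)^*(W_0+\beta\varepsilon W_1)
           +\varepsilon F_B.
\end{aligned}
\end{equation}

\begin{lemma}[absorbing the floor]\label{lem:floor}
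There are vectors $f_{ij}$, depending on $\varepsilon$, in the tensor product
of an auxiliary space with Eve's space, such that $\sigma(A_\alpha,B_\beta)$
is the partial trace of $\proj{f(\alpha,\beta)}$ over the auxiliary space,
where
\begin{equation}\label{eq:f}
 f(\alpha,\beta)=f_{00}+\alpha\varepsilon f_{10}+\beta\varepsilon f_{01}
 +\alpha\beta\varepsilon^2f_{11}.
\end{equation}
Their inner products are
\begin{equation}\label{eq:f-gram}
 \langle f_{ij},f_{kl}\rangle=\tr\Bigl[\rho^{\otimes n}
 \bigl((V_i^*V_k+\varepsilon\delta_{i0}\delta_{k0}F_A)\otimes
 (W_j^*W_l+\varepsilon\delta_{j0}\delta_{l0}F_B)\bigr)\Bigr],
\end{equation}
and hence
$\langle f_{ij},f_{kl}\rangle=\langle e_{ij},e_{kl}\rangle+O(\varepsilon)$.
\end{lemma}

\begin{proof}
Define operators into a direct sum by
\[
 V_0'x=\bigl(V_0x,\ (\varepsilon F_A)^{1/2}x\bigr),\qquad V_1'x=(V_1x,\ 0),
\]
and define $W_j'$ likewise. Then
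$V_i'^*V_k'=V_i^*V_k+\varepsilon\delta_{i0}\delta_{k0}F_A$, so that
$A_\alpha=(V_0'+\alpha\varepsilon V_1')^*(V_0'+\alpha\varepsilon V_1')$, and
similarly for $B_\beta$. The vectors
$f_{ij}=(V_i'\otimes W_j'\otimes I)\psi^{\otimes n}$ have the required
properties.
\end{proof}

\begin{theorem}[dilution gate]\label{thm:dilution}
Suppose the frame has level $q<1/7$ and $A_{\pm1},B_{\pm1}$ are filters for
all small $\varepsilon>0$. Then the source yields a key.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:floor}, the operators $\sigma_{st}=\proj{f(s,t)}$ form a
cover of dimension at most four. We estimate its two parameters as
$\varepsilon\to0$.

For the cross ratio, let
$\ell(u,v)=\log\|f_{00}+uf_{10}+vf_{01}+uvf_{11}\|^2$. Then
\[
 -\log\Xi=\int_{-\varepsilon}^{\varepsilon}\int_{-\varepsilon}^{\varepsilon}
 \partial_u\partial_v\ell\,\mathrm du\,\mathrm dv.
\]
The integrand is a rational function of $u$, $v$, and the inner products
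\eqref{eq:f-gram}, with denominator tending to one. Uniformly on the square,
it tends to
\[
 2\re\langle e_{00},e_{11}\rangle+2\re\langle e_{10},e_{01}\rangle
 -4\re\langle e_{00},e_{10}\rangle\re\langle e_{00},e_{01}\rangle,
\]
which is at least $2-6q$ by~\eqref{eq:level}. Thus
\begin{equation}\label{eq:Xi-bound}
 \log\Xi\le-\bigl(8-24q+o(1)\bigr)\varepsilon^2.
\end{equation}

For the overlap, write $f=f(1,1)$ and $f'=f(-1,-1)$. The cover has rank one,
so
\[
 \sqrt\Omega=\frac{|\langle f,f'\rangle|^2}{\|f\|^2\|f'\|^2}
 =1-\frac{\operatorname{dist}(f,\C f')^2}{\|f\|^2}
 \ge1-\frac{\|f-f'\|^2}{\|f\|^2}.
\]
Here $\|f\|\to1$, and $f-f'=2\varepsilon(f_{10}+f_{01})$ has squared norm at
most $(16q+o(1))\varepsilon^2$. Therefore
\begin{equation}\label{eq:Omega-bound}
 \log\Omega\ge-\bigl(32q+o(1)\bigr)\varepsilon^2.
\end{equation}
Since $q<1/7$ means $32q<8-24q$, we have $\Omega>\Xi>0$ for all small
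$\varepsilon$. Fix such an $\varepsilon$ and apply
Lemma~\ref{lem:repetition}.
\end{proof}

\section{Key agreement and the threshold theorems}\label{sec:assembly}

\begin{theorem}[frame criterion]\label{thm:frame}
Every source with an admissible violating frame yields a key.
\end{theorem}

\begin{proof}
Lemma~\ref{lem:normalization} gives an admissible frame of level $q<1$. Choose
$n$ with $q^n<1/7$. By Theorem~\ref{thm:multiplication}, the $n$th tensor power
of the frame satisfies the hypotheses of Theorem~\ref{thm:dilution}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:body}]
Choose vectors violating \eqref{eq:body}, and put $V_i=\bra{x_i}$,
$W_j=\bra{y_j}$. For a small $c>0$, let Alice's measurement consist of the five
effects
\[
 c\proj{x_0},\qquad c\proj{x_0+\omega x_1}\quad(\omega^4=1),
\]
and their complement to the identity. Then $V_0^*V_0=\proj{x_0}$ is a filter,
and
\[
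 V_0^*V_1=\ket{x_0}\bra{x_1}
 =\frac14\sum_{\omega^4=1}\omega\proj{x_0+\omega x_1}
\]
is accessible. With the analogous measurement for Bob the frame is admissible,
and Theorem~\ref{thm:frame} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thresholds}, part 1]
Take one of the bases as the computational basis, and let $\Phi$ be the
projector onto $d^{-1/2}\sum_x\ket{xx}$. For the $j$th basis let
$\Pi_j=\sum_v\proj{v\otimes\bar v}$ be the projector onto agreement. We have
$\Pi_j\ge\Phi$, and unbiasedness gives $\tr\Pi_j\Pi_k=1$ for $j\ne k$. Hence
the $d+1$ projectors $\Pi_j-\Phi$, each of rank $d-1$, are mutually orthogonal
and sum to $I-\Phi$. Consequently
\begin{equation}\label{eq:design}
 \sum_j\Pi_j=I+d\Phi,\qquad 1-Q=\frac{1+d\tr\rho\Phi}{d+1}.
\end{equation}
Thus $Q<(d-1)/(d+1)$ is equivalent to $d\tr\rho\Phi>1$.

Put $p_{xy}=\bra{xy}\rho\ket{xy}$. If
$|\bra{xx}\rho\ket{yy}|\le\sqrt{p_{xy}p_{yx}}$ for all $x\ne y$, then
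\[
 d\tr\rho\Phi=\sum_{x,y}\bra{xx}\rho\ket{yy}
 \le\sum_xp_{xx}+\sum_{x\ne y}\frac{p_{xy}+p_{yx}}2=1.
\]
Below the threshold there is therefore a pair $x\ne y$ for which the frame
$V_0=W_0=\bra x$, $V_1=W_1=\bra y$ is violating. It is admissible: $\proj x$
is proportional to an effect, and the projectors of $d+1$ mutually unbiased
bases span all operators~\cite{wootters}. Theorem~\ref{thm:frame} gives a key.

Conversely, $\sum_j\Pi_j/(d(d+1))$ is a separable state, and
by~\eqref{eq:design} its error rate is $(d-1)/(d+1)$. Its mixtures with $I/d^2$
are separable, have maximally mixed marginals, and realize all error rates up
to $(d-1)/d$. They yield no key~\cite{curty}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thresholds}, part 2]
If $m\ge\eta$, Eve can implement the channel by heterodyning, resending
$\ket{\sqrt\eta\,z}$ on outcome $z$, and adding Gaussian noise of mean photon
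number $m-\eta$. The data of Alice and Bob are independent given $z$, so there
is no key~\cite{maurer}.

Let $m<\eta$. Alice's preparation is equivalent to heterodyning one half of
$\sqrt{1-\lambda^2}\sum_j\lambda^j\ket{jj}$ for some $0<\lambda<1$; the outcome
$z$ prepares $\ket{\lambda\bar z}$. For the state $\rho$ after the channel, the
joint density of the two outcomes $z,w$ gives, with a constant $C>0$,
\[
 e^{|z|^2+|w|^2}\bra{z,w}\rho\ket{z,w}
 =C\exp\Bigl(\lambda^2|z|^2+|w|^2
 -\frac{|w-\sqrt\eta\,\lambda\bar z|^2}{1+m}\Bigr).
\]
As in~\cite{mele}, we use only the Fock states $\ket0$ and $\ket1$. The
coefficients of $|z|^2$, $|w|^2$, and $zw$ in this expansion are
\[
 \bra{10}\rho\ket{10}=\frac{C\lambda^2(1+m-\eta)}{1+m},\quad
 \bra{01}\rho\ket{01}=\frac{Cm}{1+m},\quad
 \bra{00}\rho\ket{11}=\frac{C\lambda\sqrt\eta}{1+m}.
\]
They violate \eqref{eq:body}, because $\eta-m(1+m-\eta)=(\eta-m)(1+m)>0$.

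It remains to approximate these Fock states by an admissible frame. Let $a$ be
the annihilation operator, $\hat n=a^*a$, and $0<\mu<1$. Integration in the
Fock basis and the relation $a\ket z=z\ket z$ give
\[
 \int e^{-(1/\mu-1)|z|^2}\proj z\frac{\mathrm d^2z}\pi=\mu^{\hat n+1},\qquad
 \int z\,e^{-(1/\mu-1)|z|^2}\proj z\frac{\mathrm d^2z}\pi=\mu^{\hat n+2}a.
\]
Both weights are bounded, and the first is positive. Hence the frame
$V_0=W_0=\mu^{\hat n/2}$, $V_1=W_1=\mu^{\hat n/2}a$ is admissible. As
$\mu\to0$ these operators converge in norm to $\proj0$ and $\ket0\bra1$, so
the frame is violating for small $\mu$. Apply Theorem~\ref{thm:frame}.
\end{proof}

\begin{remark}[the six-state protocol]\label{rem:six}
For $K=\ket0\bra1$ and $\kappa=1$, the operators \eqref{eq:floor-residual} are
twice the four equatorial projectors. Formula \eqref{eq:blank-marked} and
Appendix~\ref{app:repetition} then describe the following procedure. A block of
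$n$ outcomes is \emph{blank} if they all equal $\ket0$. If the product of its
labels in $\F_5$ is $\pm1$, it is \emph{marked} with that sign with probability
$2^{2-n}\varepsilon$. Each party picks a private random sign $s$ and accepts a
group of $2L$ blocks if each of the first $L$ is blank or marked $s$, and each
of the last $L$ is blank or marked $-s$. Only acceptance is announced.

For the depolarizing channel the level is $q=Q/(1-2Q)$, and the vectors
$e_{00},e_{10},e_{01}$ are orthogonal. The constants in \eqref{eq:Xi-bound}
and~\eqref{eq:Omega-bound} then improve to $8$ and $16q^n$. Blocks of length
$n$ thus suffice for $Q<1/(2+2^{1/n})$, and already $n=2$ reaches
$0.2928\ldots$.
\end{remark}

\section{The BB84 core}\label{sec:bb84}

The operator $\ket0\bra1$ is not accessible with the $X$ and $Z$ bases, so the
multiplication gate does not apply. We keep the dilution gate on single copies
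and replace the two amplitudes $\alpha=\pm1$ by two broad Gaussian
distributions of amplitudes.

\subsection{Symmetrization}

The finite group generated by $Z$ and the Hadamard matrix permutes the four
BB84 projectors. For each signal, let the parties publicly choose a uniform
element $U$ of this group, independently of their data, and relabel their
outcomes by $U$. The relabeled outcomes are those of the average of
$(U\otimes U)\rho(U\otimes U)^*$. Eve's system together with $U$ is an
extension of this average, so she can produce it from a purification. We may
therefore replace $\rho$ by the average, which has the same error rate.

The averaged state commutes with $X\otimes X$ and $Z\otimes Z$, and the
Hadamard matrices exchange the Bell states $\Phi^-$ and $\Psi^+$. It is thus
Bell diagonal, with weights
\[
 (1-2Q+y,\ Q-y,\ Q-y,\ y)\quad\text{on}\quad
 (\Phi^+,\Phi^-,\Psi^+,\Psi^-)
\]
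for an unknown $y\in[0,Q]$. The outcome statistics do not depend on $y$. Divide
the matrix entries $\bra{01}\rho\ket{01}=\bra{10}\rho\ket{10}$,
$\bra{01}\rho\ket{10}$, and $\bra{00}\rho\ket{11}$ by $\bra{00}\rho\ket{00}$,
and call the results $p$, $r$, and $c$. Then
\begin{equation}\label{eq:bb84-parameters}
 p=\frac Q{1-Q},\quad r=\frac{Q-2y}{1-Q},\quad c=\frac{1-3Q+2y}{1-Q},\quad
 \gamma:=r+c=\frac{1-2Q}{1-Q}.
\end{equation}
The hypothesis $Q<3/14$ says exactly that $3\gamma>8p$.

\subsection{The Gaussian limit}

Fix $R>0$. In \eqref{eq:diluted} take $n=1$, $V_i=W_i=\bra i$, and
$F_A=F_B=RI$. For $|\alpha|\le R$, the operator
\[
 A_\alpha=\proj0+\alpha^2\varepsilon^2\proj1
 +\varepsilon(R+\alpha)\proj++\varepsilon(R-\alpha)\proj-
\]
is a BB84 filter, and so is $B_\beta$ for $|\beta|\le R$. Since $\rho$ commutes
with $Z\otimes Z$, formula \eqref{eq:f-gram} gives
$\langle f_{00},f_{10}\rangle=\langle f_{00},f_{01}\rangle=0$. Hence
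\[
 \frac{\langle f(\alpha,\beta),f(\alpha',\beta')\rangle}{\|f_{00}\|^2}
 =1+\varepsilon^2J+O(\varepsilon^3),
\]
where
\[
 J=p(\alpha\alpha'+\beta\beta')+r(\alpha\beta'+\alpha'\beta)
   +c(\alpha\beta+\alpha'\beta').
\]
Set $\varepsilon=N^{-1/2}$. As $N\to\infty$, the inner products of the vectors
\begin{equation}\label{eq:finite-vectors}
 \bigl(f(\alpha,\beta)/\|f_{00}\|\bigr)^{\otimes N}
\end{equation}
converge to $e^J$, uniformly in $y$ and in the amplitudes from $[-R,R]$.

The limit has a simple model. Put $u=\alpha+\beta$, $v=\alpha-\beta$, and
$p_\pm=(p\pm r)/2\in[0,p]$. Then
$J=p_+uu'+p_-vv'+c(\alpha\beta+\alpha'\beta')$, so $e^J$ is the inner product
of the weighted two-mode coherent states
\begin{equation}\label{eq:limit-vectors}
 h(\alpha,\beta)=e^{p(\alpha^2+\beta^2)/2+\gamma\alpha\beta}\,
 \ket{\sqrt{p_+}\,u}\otimes\ket{\sqrt{p_-}\,v}.
\end{equation}
For $\theta>0$ and $s,t=\pm1$, define
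\begin{equation}\label{eq:limit-source}
 \varphi_s(\alpha)=e^{-(p+\gamma+1/\theta)\alpha^2+s\alpha},\qquad
 \sigma_{st}=\iint\varphi_s(\alpha)\varphi_t(\beta)
 \proj{h(\alpha,\beta)}\,\mathrm d\alpha\,\mathrm d\beta.
\end{equation}
The functions $\varphi_s$ do not depend on $y$.

\begin{lemma}[Gaussian margin]\label{lem:margin}
If $3\gamma>8p$ and $\theta$ is large enough, the parameters
\eqref{eq:Omega-Xi} of the operators \eqref{eq:limit-source} satisfy
$\inf_y\Omega>\sup_y\Xi>0$.
\end{lemma}

\begin{proof}
Put $\theta'=1/(2\gamma+1/\theta)$. The trace of the integrand
in~\eqref{eq:limit-source} is
\begin{equation}\label{eq:gaussian-weight}
 \exp\Bigl(-\frac{u^2}{2\theta}-\frac{v^2}{2\theta'}
 +\frac{s+t}2\,u+\frac{s-t}2\,v\Bigr).
\end{equation}
Up to a common factor, $w_{++}=w_{--}=e^{\theta/2}$ and
$w_{+-}=w_{-+}=e^{\theta'/2}$. Therefore
\begin{equation}\label{eq:bb84-Xi}
 \theta+\log\Xi=\theta'<\frac1{2\gamma}.
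\end{equation}

For $s=t$, the variables $u$ and $v$ are independent
under~\eqref{eq:gaussian-weight}. The law of $v$ does not depend on $s$, so the
second mode does not contribute to $\Omega$. The variable $u$ is normal with
mean $s\theta$ and variance $\theta$. The first mode is thus in a Gaussian
state whose quadrature $a+a^*$ has mean $2s\theta\sqrt{p_+}$ and variance
$\nu^2=1+4p_+\theta$, and whose conjugate quadrature is that of the vacuum.
The squared mean equals $\theta(\nu^2-1)$. With $\xi=\sqrt{1-\nu^{-2}}$,
Lemma~\ref{lem:gaussian} gives $\log\Omega=-2\theta\xi^2/(1+\xi)$. Since
$0\le\xi<1$ and $p_+\le p$,
\begin{equation}\label{eq:bb84-Omega}
 \theta+\log\Omega
 =\theta(1-\xi^2)\Bigl(1-\frac{\xi^2}{(1+\xi)^2}\Bigr)
 \ge\frac{3\theta}{4\nu^2}\ge\frac3{16p+4/\theta}.
\end{equation}
The last quantity exceeds $1/(2\gamma)$ as soon as $6\gamma>16p+4/\theta$.
\end{proof}

\subsection{Return to finite blocks}

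\begin{proof}[Proof of Theorem~\ref{thm:bb84}]
Fix $\theta$ as in Lemma~\ref{lem:margin}, and choose
$\inf_y\Omega>\Omega_0>\Xi_0>\sup_y\Xi$. Both parameters
in~\eqref{eq:Omega-Xi} are unchanged by a common scaling of the four
operators. They are continuous in trace norm, by the Powers--St\o rmer
inequality $\|\sqrt\sigma-\sqrt\tau\|_2^2\le\|\sigma-\tau\|_1$~\cite{powers}.

The integrand in~\eqref{eq:limit-source} is continuous in $(\alpha,\beta,y)$ in
trace norm, and its norm \eqref{eq:gaussian-weight} is a Gaussian independent
of $y$. We may therefore replace the integrals by Riemann sums over
$\Gamma\times\Gamma$, for a sufficiently wide and fine finite grid
$\Gamma\subset[-R,R]$, and retain $\Omega>\Omega_0$ and $\Xi<\Xi_0$ with a
margin uniform in $y$.

For a fixed grid, the two parameters are continuous functions of the Gram
matrix of the $|\Gamma|^2$ vectors. Indeed, up to an isometry the vectors are
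the columns of the square root of that matrix. For one sufficiently large $N$
and all $y$, both inequalities thus persist when the vectors
\eqref{eq:limit-vectors} are replaced by \eqref{eq:finite-vectors}. By
Lemma~\ref{lem:floor}, the resulting four operators are, up to a common factor,
a cover of the BB84 filters
\[
 \sum_{\alpha\in\Gamma}\varphi_s(\alpha)A_\alpha^{\otimes N},\qquad
 \sum_{\beta\in\Gamma}\varphi_t(\beta)B_\beta^{\otimes N}.
\]
Its dimension is at most $|\Gamma|^2$. The filters, the numbers
$\Omega_0,\Xi_0$, and the outcome statistics depend only on $Q$, so
Lemma~\ref{lem:repetition} completes the proof.
\end{proof}

\begin{remark}[general attacks]\label{rem:general}
Our theorems are stated for independent copies. After a vanishing fraction of
the signals is disclosed for parameter estimation, each protocol consists of a
fixed operation on blocks, followed by one-way error correction and privacy
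amplification. In finite dimension, Renner's de Finetti
reduction~\cite[Chapter~6]{renner} gives protocols of this form the same
asymptotic rate against general attacks. For the Gaussian channel we claim
security against collective attacks only.
\end{remark}

\begin{remark}[what remains open]\label{rem:bb84}
With private bases, the BB84 threshold lies between $3/14$ and $1/4$. The loss
in our argument is the factor $3/4$ in~\eqref{eq:bb84-Omega}: without it the
condition would be $\gamma>2p$, that is, $Q<1/4$. In higher dimension,
Theorem~\ref{thm:body} leaves undecided the entangled states that belong
to~$\body$.
\end{remark}

\appendix

\section{The repetition estimate}\label{app:repetition}

Here we prove Lemma~\ref{lem:repetition}. The alternating pattern comes from
Maurer and Wolf~\cite{maurerwolf}, and the bound on Eve's error follows
Nussbaum and Szko\l a~\cite{nussbaum}. We use the following standard
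theorem~\cite{devetak,renner}. Given independent copies of a state with
classical bits $S,T$ and a finite-dimensional system $E$, one-way error
correction and privacy amplification achieve every key rate below
$H(S|E)-H(S|T)$. With two-universal hashing, the protocol needs only a lower
bound on $H(S|E)$ and an upper bound on $\Pr(S\ne T)$.

For an integer $L$, consider the filters
\[
 A_s^{\otimes L}\otimes A_{-s}^{\otimes L},\qquad
 B_t^{\otimes L}\otimes B_{-t}^{\otimes L},
\]
scaled by a common factor so that their weights are at most one. For each group
of signals, Alice picks a private uniform sign $S$ and accepts with the
probability prescribed by the corresponding filter. Bob does the same with a
sign $T$. They announce their decisions and keep the groups accepted by both.
These form a positive fraction of all groups, and they are independent of one
another and of the discarded ones. Give Eve the tensor products of the cover.

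Put $P=w_{++}w_{--}$. Each of the two agreements has weight $P^L$, and each
disagreement has weight $(\Xi P)^L$. Since $\Xi<\Omega\le1$, the total weight
is at most $4P^L$, and
\begin{equation}\label{eq:rep-error}
 \Pr(S\ne T)\le\Xi_0^L.
\end{equation}

Write the spectral decompositions $\sigma_{++}^{\otimes L}=\sum_i\lambda_iP_i$
and $\sigma_{--}^{\otimes L}=\sum_j\mu_jQ_j$, with one term for each distinct
eigenvalue. Each has at most $(L+1)^D$ terms. On the two agreements Eve holds
\[
 \Sigma_+=\sum_{i,j}\lambda_i\mu_j\,P_i\otimes Q_j,\qquad
 \Sigma_-=\sum_{i,j}\lambda_i\mu_j\,Q_j\otimes P_i.
\]
For any projector $\Pi$, let
$Y_{ij}=(P_i\otimes Q_j)\Pi(Q_j\otimes P_i)$ and
$Y_{ij}'=(P_i\otimes Q_j)(I-\Pi)(Q_j\otimes P_i)$. Then
\begin{align*}
 \tr\Sigma_+\Pi+\tr\Sigma_-(I-\Pi)
 &\ge\sum_{i,j}\lambda_i\mu_j\bigl(\|Y_{ij}\|_2^2+\|Y_{ij}'\|_2^2\bigr)\\
 &\ge\frac12\sum_{i,j}\lambda_i\mu_j\|Y_{ij}+Y_{ij}'\|_2^2
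 =\frac12\sum_{i,j}\lambda_i\mu_j(\tr P_iQ_j)^2\\
 &\ge\frac{\bigl(\sum_{i,j}\sqrt{\lambda_i\mu_j}\,\tr P_iQ_j\bigr)^2}
          {2(L+1)^{2D}}
 =\frac{(\Omega P)^L}{2(L+1)^{2D}}.
\end{align*}
An optimal test between two hypotheses can be taken projective. Hence Eve
misidentifies $S$ with probability
$p_{\mathrm{err}}\ge\Omega_0^L/(8(L+1)^{2D})$. Conditional entropy is at
least conditional min-entropy, so
\[
 H(S|E)\ge-\log_2(1-p_{\mathrm{err}})\ge\frac{\Omega_0^L}{8(L+1)^{2D}}.
\]
On the other hand, \eqref{eq:rep-error} and Fano's inequality give
$H(S|T)=O(L\,\Xi_0^L)$. Since $\Omega_0>\Xi_0$, the difference of these bounds
is positive for some $L$ depending only on $\Omega_0$, $\Xi_0$, and $D$. This
proves the lemma.

\section{The Gaussian overlap}\label{app:gaussian}

Normalize the quadratures of one mode so that the vacuum has variance one in
each.

\begin{lemma}[displaced Gaussian states]\label{lem:gaussian}
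Let $\nu\ge1$, and let $\tau_\pm$ be the Gaussian states with covariance matrix
$\operatorname{diag}(\nu^2,1)$ and mean vectors $(\pm b,0)$. Then
\[
 \tr\sqrt{\tau_+}\sqrt{\tau_-}
 =\exp\Bigl(-\frac{b^2}{\nu\bigl(\nu+\sqrt{\nu^2-1}\bigr)}\Bigr).
\]
\end{lemma}

\begin{proof}
For $\nu=1$ this is the squared overlap of two coherent states. Let $\nu>1$. A
common squeezing turns $\tau_\pm$ into thermal states with covariance $\nu I$
and means $(\pm b/\sqrt\nu,0)$. The thermal state proportional to
$e^{-2\zeta a^*a}$ has covariance $(\coth\zeta)I$. If $\nu=\coth\zeta$, its
square root is therefore proportional to the thermal state with covariance
$\nu'I$, where
\[
 \nu'=\coth(\zeta/2)=\nu+\sqrt{\nu^2-1}.
\]
The trace of a product is proportional to the integral of the product of the
Wigner functions. For two Gaussians of covariance $\nu'I$ whose centers are
$\Delta$ apart, this integral is $e^{-\Delta^2/(4\nu')}$ times its value at
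$\Delta=0$. At $\Delta=0$ the trace in question equals one. Substitute
$\Delta=2b/\sqrt\nu$.
\end{proof}

\end{document}
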